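\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newcommand{\E}{\mathbb E}
\newcommand{\p}{\mathbb P}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\K}{\mathcal K}
\newcommand{\R}{\mathcal R}
\newcommand{\B}{\mathcal B}
\newcommand{\G}{\mathcal G}
\newcommand{\T}{\mathcal T}
\newcommand{\eps}{\varepsilon}

\title{Sharp rates of normal approximation for combinatorial
optimization problems on random graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Cao proved a central limit theorem for functions of a weighted sparse
Erd\H{o}s--R\'enyi graph whose increments can be approximated locally. His
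error bound is never smaller than $n^{-1/48}$. We find the best exponent that
his hypotheses allow. If the mean degree is $\lambda$ and the depth $k$
approximation has mean square error $O(\alpha^k)$, the Kolmogorov distance is
$O(n^{-1/2})$ when $\lambda^2\alpha<1$. Otherwise it is at most
$n^{-\log(1/\alpha)/(4\log\lambda)+o(1)}$. Both exponents are attained. A second
criterion gives the rate $n^{-1/2}$ for maximum weight matching and
$\lambda$-diluted minimum matching at every $\lambda$. Up to logarithms, we obtain
the same rate for optimal edge cover and for minimum perfect matching on the
complete graph.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background and motivation}

The objective method gives laws of large numbers for many optimization problems
on graphs with independent edge weights \cite{Ald,GNS,W12}. Cao \cite{Cao}
showed that its main input, called Property GLA in his formulation, also gives
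a central limit theorem on sparse Erd\H{o}s--R\'enyi graphs. He applied this to
maximum weight matching, $\lambda$-diluted minimum matching and optimal edge
cover. Sturm and Wemheuer \cite{SW} extended his method to inhomogeneous graphs.
Jing, Lam and Sen \cite{JLS} proved a central limit theorem for maximum weight
matching with prescribed bounded degrees.

Cao's bound is far from the classical rate $n^{-1/2}$. If $\delta_k$ is the mean
square error of the local approximation at depth $k$, it contains the terms
$\delta_k^{1/8}$ and $((2\lambda+3)^kn^{-1/3})^{1/16}$. It also does not reach
minimum perfect matching on the complete graph, the first problem proposed in
\cite[Section 7]{Cao}; see also \cite{HW}. Mordant \cite{Mor} has since proved a
central limit theorem for the bipartite version with uniform costs. The
nonbipartite problem is listed as open in \cite{JLS}.

This paper determines the rate that Property GLA guarantees. It then proves the
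rate $n^{-1/2}$ for all four problems just named, with a logarithmic loss for the
two that live on the complete graph.

\subsection{Setting}

Let $G=G_n$ be the graph on $[n]$ in which each pair is present independently
with probability $p=\lambda_n/n$, with i.i.d.\ weights of law $F_n$. Unless
stated otherwise, $\lambda_n\to\lambda\in(0,\infty)$. Let $\mathbf K_n$ be the
complete graph with i.i.d.\ costs distributed as $n\,\mathrm{Exp}(1)$.

We write $x=(e,w)$ for a pair $e$ carrying a weight $w$. Let $\nu$ be the
measure on such $x$ which equals $pF_n$ on each pair. For a function $f$ of the
weighted graph, put
\[ D_xf:=f(G-e+x)-f(G-e). \]
This does not depend on the state of $e$ in $G$. An \emph{envelope} for $f$ is a
function $H\ge1$, possibly depending on $n$, such that $|D_xf|\le H_x:=H(w)$
almost surely. Our regularity condition is that $f$ has an envelope with
\begin{equation}\label{reg} \sup_n\int H^6\,dF_n<\infty. \end{equation}
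It follows from the regularity condition of \cite[Theorem 2.4]{Cao} by averaging
the function $H(w,w')$ used there over $w'$. Let $\sigma_n^2:=\Var f(G)$ and
\[ \K(X):=\sup_t\big|\p\big(X-\E X\le t\sqrt{\Var X}\big)-\Phi(t)\big|, \]
where $\Phi$ is the standard normal distribution function. Positive constants
$c,C$ may depend on the fixed parameters of a statement, but not on $n$ or on
the depth $k$. In proofs, $n$ is large.

\section{Main Results}

We state the applications first and the general theorems in Section
\ref{s:general}.

\subsection{Maximum weight matching}

Let $M(G)$ be the largest total weight of a matching in $G$.

\begin{theorem}\label{t:mwm}
Suppose that the variance of $F_n$ is bounded away from zero, and that $F_n$ has
a density $\rho_n$ on $[0,\infty)$ such that, for a constant $\kappa$,
\begin{equation}\label{hazard}
\bar F_n(s):=F_n((s,\infty))\le\kappa\rho_n(s),\qquad s\ge0.
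\end{equation}
Then $\K(M(G_n))\le Cn^{-1/2}$.
\end{theorem}

This covers $\mathrm{Exp}(1)$ weights for every $\lambda$. It also covers
$\lambda$-diluted minimum matching on $\mathbf K_n$, where each unmatched vertex
costs $\lambda/2$. Indeed, that optimum is $\lambda n/2-M(G)$, where $G$ consists
of the edges of cost $\ell<\lambda$, with weights $\lambda-\ell$. These weights
satisfy \eqref{hazard} with $\kappa=\lambda e^{\lambda/n}$.

\subsection{Optimal edge cover}

Let $EC(\mathbf K_n)$ be the least cost of a set of edges meeting every vertex.

\begin{theorem}\label{t:ec}
We have $\K(EC(\mathbf K_n))\le C(\log n)^8n^{-1/2}$.
\end{theorem}

\subsection{Minimum perfect matching}

For even $n$, let $PM(\mathbf K_n)$ be the least cost of a perfect matching.

\begin{theorem}\label{t:pm}
There is an absolute constant $C$ such that, for even $n\ge4$,
\[ \sup_t\bigg|\p\bigg(\frac{PM(\mathbf K_n)-\pi^2n/12}
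{\sqrt{2(\zeta(2)-\zeta(3))n}}\le t\bigg)-\Phi(t)\bigg|
\le\frac{C(\log n)^C}{\sqrt n}. \]
\end{theorem}

The variance constant was predicted by Malatesta, Parisi and Sicuro \cite{MPS}.

\subsection{The general results}\label{s:general}

Let $B_k(v,G)$ be the union of the paths of length at most $k$ from $v$. Let
$G^e$ be $G$ with the pair $e$ resampled. Let $T_k$ be a Galton--Watson tree with
Poisson$(\lambda)$ offspring and i.i.d.\ weights of law $F$, cut at depth $k$.
Form $\tilde T_k$ by joining an independent copy of $T_{k-1}$ to the root of
$T_k$ by an edge with an independent weight of law $F$.

\begin{definition}[\cite{Cao}]
The function $f$ has \emph{Property GLA} for $\lambda,F$ if
$\lambda_n\to\lambda$, $d_{TV}(F_n,F)\to0$, and there are functions $L_k,U_k$ of
pairs of rooted weighted trees with the following properties.
\begin{itemize}
\item[(A1)] If $e=(v,u)$ and $B=B_k(v,G)$, $B'=B_k(v,G^e)$ are trees, then
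$f(G)-f(G^e)$ lies in $[L_k(B,B'),U_k(B,B')]$.
\item[(A2)] $L_k,U_k$ are invariant under simultaneous relabeling of the trees.
\item[(A3)] $\delta_k\to0$, where $\delta_k$ is the larger of the second moments
of $(U_k-L_k)(\tilde T_k,T_k)$ and $(U_k-L_k)(T_k,\tilde T_k)$.
\end{itemize}
\end{definition}

Our main theorem assumes no more than \cite[Theorem 2.4]{Cao}. Set $\delta_0:=1$
and
\[ \tau_n:=n^{-1/2}+|\lambda_n-\lambda|+d_{TV}(F_n,F)^{1/2}. \]

\begin{theorem}\label{t:main}
Assume Property GLA and \eqref{reg}, and fix $\Lambda>\max(\lambda,1)$. Then for
all $k\ge1$ and all $n$,
\[ \K(f(G_n))\le C\,\frac n{\sigma_n^2}
\bigg(\delta_k^{1/2}+\tau_n\sum_{j=0}^{k-1}\Lambda^j\delta_j^{1/2}\bigg). \]
\end{theorem}

The resulting power of $n$ cannot be improved for any $\lambda$ or any
exponential rate of decay.

\begin{theorem}\label{t:sharp}
Let $\lambda>0$ and $0<\alpha<1$. Assume Property GLA and \eqref{reg}, with
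$\delta_k=O(\alpha^k)$, $\tau_n=O(n^{-1/2})$ and $\sigma_n^2\ge cn$. Then
\[ \K(f(G_n))\le\begin{cases}Cn^{-1/2},&\lambda^2\alpha<1,\\
n^{-\log(1/\alpha)/(4\log\lambda)+o(1)},&\lambda^2\alpha\ge1.\end{cases} \]
For every $\lambda$ and $\alpha$, some $f$ satisfies these assumptions and the
reverse inequality, with $c$ in place of $C$.
\end{theorem}

Thus when $\lambda^2\alpha>1$, the rate $n^{-1/2}$ needs information beyond
Property GLA. A first moment bound on second differences is enough. Define the
\emph{susceptibility}
\[ \chi:=\frac1n\iint H_xH_y\,\E|D_xD_yf|\,\nu(dx)\nu(dy). \]
Call $f$ \emph{additive} if it is the sum, over connected components, of a
function invariant under relabeling. In that case let $\varphi(w)$ be the change
in $f$ when two isolated vertices are joined by an edge of weight $w$.

\begin{theorem}\label{t:add}
Suppose that $f$ is additive and satisfies \eqref{reg}, and that
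$\Var\varphi(w)\ge c$ for $w\sim F_n$. Then $\sigma_n^2\asymp n$ and
$\K(f(G_n))\le C(1+\chi)n^{-1/2}$.
\end{theorem}

No local approximation is assumed here. The theorem rests on the following
estimate, in which $np$ need not be bounded.

\begin{prop}\label{p:cf}
Let $f$ have an envelope with $p\int H\,dF_n\le1$. Then, with an absolute
constant $C$, for all real $s$,
\[ \big|\E e^{is(f-\E f)}-e^{-\sigma_n^2s^2/2}\big|
\le C|s|^3\Big(n\chi+\int H^3d\nu\Big)+Cs^2p\int H^2d\nu. \]
\end{prop}

\section{Applications of Theorem \ref{t:add} and Proposition \ref{p:cf}}

In both problems, removing a vertex changes the optimum along one alternating
trail. A given vertex is the far end of that trail with probability $O(1/n)$.
By adding new vertices, we turn this into a bound on second differences. Probing
an optimum with an extra vertex is an idea of W\"astlund \cite{W08}.

\subsection{Maximum weight matching}

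Put $h_v(G):=M(G)-M(G-v)\ge0$ and $\nabla_{z,v}(G):=h_v(G)-h_v(G-z)$. According
to the partner of $v$,
\begin{equation}\label{cavity}
h_v(G)=\max\Big(0,\ \max_{u\sim v}\big(w_{uv}-h_u(G-v)\big)\Big).
\end{equation}
Optimal matchings are almost surely unique. Those of $G$ and $G-z$ agree, or
differ along a single alternating path from $z$. Indeed, any other component of
their symmetric difference could be switched in both, contradicting uniqueness.

\begin{lemma}\label{l:pendant}
Let $G$ have $m+1$ vertices, any edge probability $p<1$, and weights satisfying
\eqref{hazard}. For distinct vertices $z,a$,
\[ \E|\nabla_{z,a}(G)|\le\frac{2\kappa}{m(1-p)^m}. \]
\end{lemma}

\begin{proof}
At most one vertex other than $z$ is matched in exactly one of $G$ and $G-z$. By
symmetry, $a$ is that vertex with probability at most $1/m$. For $v\ne z,a$, let
$s_v=h_v(G-a)$ and $s_v'=h_v(G-a-z)$. Suppose the only edge at $a$ is $av$, with
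weight $w$. Then $a$ is matched in $G$ exactly when $w>s_v$, and in $G-z$
exactly when $w>s_v'$. Hence
\[ p(1-p)^{m-1}\sum_v\E|\bar F_n(s_v)-\bar F_n(s_v')|\le1/m. \]
By \eqref{hazard}, $\E w\le\kappa$ and
\[ \E|(w-s)_+-(w-s')_+|=\Big|\int_s^{s'}\bar F_n\Big|
\le\kappa|\bar F_n(s)-\bar F_n(s')|,\qquad s,s'\ge0. \]
Apply \eqref{cavity} at $a$ in $G$ and in $G-z$, and bound the difference of the
maxima by the sum of the differences. This gives
\[ \E|\nabla_{z,a}|\le\kappa p+\kappa p\sum_v\E|\bar F_n(s_v)-\bar F_n(s_v')|. \]
Since $mp\le(1-p)^{-m}$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:mwm}]
The function $M$ is additive, with $\varphi(w)=w$ and envelope $1+w$. Condition
\eqref{hazard} gives $\bar F_n(s)\le e^{-s/\kappa}$, and hence \eqref{reg}. By
Theorem \ref{t:add}, it remains to show that $\chi=O(1)$. Pairs $x,y$ that share
a vertex contribute $O(1)$, since $|D_xD_yM|\le2H_x$.

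Let $x=(uv,w)$ and $y=(ab,w')$ be disjoint, and put $G_0=G-uv-ab$. We have
\[ D_xM=\big(w-M(G-uv)+M(G-u-v)\big)_+. \]
Use this formula first for $x$ and then for $y$. Since the positive part is
$1$-Lipschitz,
\begin{equation}\label{four}
|D_yD_xM|\le|M(G_0)-M(G_0-u-v)-M(G_0-a-b)+M(G_0-u-v-a-b)|.
\end{equation}
The expression inside the absolute value is a sum of four terms
$\nabla_{z,z'}(G_0-S)$, with $z\in\{u,v\}$, $z'\in\{a,b\}$ and $|S|\le2$. The
law of $G_0$ is that of $G$ conditioned on an event of probability $(1-p)^2$.
So Lemma \ref{l:pendant} bounds the expectation of \eqref{four} by $C/n$, and
$\chi=O(1)$.
\end{proof}

\subsection{Optimal edge cover}

In this subsection $\theta=10\log n$ and $\lambda=2\theta$. For
$S\subseteq[n]$, let $Q(S)$ be the least cost of covering $S$ by edges of
$\mathbf K_n$, when any vertex may instead pay a penalty $\theta$. We regard a
penalty as an edge to a dummy vertex. Let $m_v$ be the minimum of $\theta$ and
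the costs at $v$, and let $\bar m=n^{-1}\sum_vm_v$. Orient $\mathbf K_n$ so that
all outdegrees are at least $n/2-1$. The cheapest outgoing costs are independent
exponentials, so $\p(\bar m>5)\le e^{-cn}$.

\begin{lemma}\label{l:cover}
If $|S|\ge n-2$ and $z,v\in S$ are distinct, then
\[ \E|Q(S)-Q(S-v)-Q(S-z)+Q(S-z-v)|\le C/n. \]
\end{lemma}

\begin{proof}
Add two vertices $a,b$ with costs of the same law, and let
$S^+=S\cup\{a,b\}$. Let $A,A'$ be the almost surely unique optimal covers of
$S^+$ and $S^+-z$. We claim that their degrees differ at no more than one vertex
besides $z$.

If $A'$ covers $z$, then $A=A'$. Otherwise, at each vertex pair as many edges of
$A\setminus A'$ with edges of $A'\setminus A$ as possible. This splits
$A\triangle A'$ into alternating trails. Let $P$ be one that starts at $z$. At
every vertex, the degrees in $A\triangle P$ and $A'\triangle P$ lie between
those in $A$ and $A'$. Thus $A\triangle P$ covers $S^+-z$ and $A'\triangle P$
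covers $S^+$. The total cost is unchanged, so $A=A'\triangle P$, which proves
the claim.

Keep $Q$ and $m_u$ as defined on $[n]$. The numbers $Q(S)-Q(S-v)$ and
$Q(S-z)-Q(S-z-v)$ lie in $[0,m_v]$. Let $I_v$ be the open interval between them,
and consider the event
\[ w_{ab}\le1,\quad w_{av}\in I_v,\quad w_{au}>m_u\ \ (u\in[n]-v),\quad
w_{bu}>1+m_u\ \ (u\in[n]). \]
Given the costs on $[n]$, it has probability at least
$cn^{-2}e^{-2\bar m}|I_v|$. These events are disjoint as $v$ ranges over $S-z$.

On this event, an edge $bu$ can be replaced at a saving by $ab$ and the cheapest
option for $u$. So both covers contain $ab$. They then contain no edge $au$ with
$u\in[n]-v$, and exactly one of them contains $av$. Hence $a$ has degrees $1$ and
$2$ in the two covers, and $b$ is its neighbor in both. By the claim, at most one
ordered pair of vertices of $S^+-z$ has this property. Symmetry now gives
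$\sum_v\E[e^{-2\bar m}|I_v|]\le C$. Finish by using $|I_v|\le\theta$, the tail
bound for $\bar m$, and symmetry in $v$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:ec}]
Let $f=Q([n])$. It is a function of the graph $G$ of edges of cost at most
$\lambda$, with envelope $H=\lambda$. Adding an edge $uv$ of cost $w$ lowers
$Q(S)$ by $(Q(S)-Q(S-u-v)-w)_+$. So \eqref{four} holds for $f$, with vertices
removed from the set to be covered. Lemma \ref{l:cover} gives
$\chi\le C\lambda^5$. By Proposition \ref{p:cf}, $\psi(s)=\E e^{is(f-\E f)}$
satisfies
\begin{equation}\label{ec1}
|\psi(s)-e^{-\sigma_n^2s^2/2}|\le C\lambda^5(n|s|^3+s^2).
\end{equation}

Call a vertex $a$ \emph{pinned} if it has an edge of cost at most $1$, and each
of its other edges $au$ costs more than $1+\max(1,m_u)$. By the replacement
argument above, its cheap edge is in the optimal cover. Let $N$ count the pinned
vertices. Conditioning on the costs not incident to $a$ shows that $\E N\ge cn$.
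Adding an edge to $G$ can change the status only of its ends and their
neighbors. So $\Var N\le Cn\lambda^3$ by the Efron--Stein inequality.

Being pinned depends only on the numbers $\max(w_e,1)$. Condition on these, and
on all costs except those of the cheap edges at pinned vertices. Then $f$ is a
constant plus at least $N/2$ independent variables with density proportional to
$e^{-w/n}$ on $[0,1]$. Hence $\sigma_n^2\ge cn$ and
\begin{equation}\label{ec2}
|\psi(s)|\le e^{-cns^2}+C\lambda^3/n,\qquad|s|\le1.
\end{equation}
Apply Esseen's smoothing inequality on $|s|\le1$, using \eqref{ec1} for
$|s|\le n^{-1/2}\log n$ and \eqref{ec2} elsewhere. This gives
$\K(f)\le C(\log n)^8n^{-1/2}$.

Finally, $0\le EC(\mathbf K_n)-f\le\sum_v(\min_uw_{uv}-\theta)_+$. The right side
has $L^2$ norm $O(n^{-3})$ and vanishes with probability $1-O(n^{-8})$. So the
bound passes to $EC(\mathbf K_n)$.
\end{proof}

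\section{Application of Lemma \ref{l:pendant} to minimum perfect matching}

In this section $K_n$ has $\mathrm{Exp}(1)$ costs $\ell_e$, and $\mathcal C_k$
denotes the least cost of a matching with $k$ edges. The symbols $\lesssim$ and
$\tilde O$ hide factors $C(\log n)^C$ with $C$ absolute. We use the following
theorem of W\"astlund \cite{W08}: for even $n$,
\begin{equation}\label{wast}
\frac{\pi^2}{12}<\E\,\mathcal C_{n/2}(K_n)<\frac{\pi^2}{12}+\frac{\log n}n.
\end{equation}
His proof follows the mean through the steps $(k,n)\to(k-1,n-1)$. We follow the
characteristic function through the same steps. Each step leaves one more vertex
unmatched, so most steps concern a diluted problem, where Lemma \ref{l:pendant}
is effective.

\subsection{A quantitative estimate for the diluted problem}

For $1/(n+1)\le q<1$, put $y=\log(1/q)$, $\theta=y/(1+q)$, $\lambda=2\theta$, and
\[ \Psi_q(x)=\frac{1+q}{1+e^{(1+q)(\theta-x)}},\qquad
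(\T\Psi)(x)=\exp\Big(-\int_0^{\lambda-x}\Psi\Big),\qquad0\le x\le\lambda. \]
Then $\Psi_q$ is a distribution function on $[0,\lambda]$, with
$\T\Psi_q=\Psi_q$ and $\int_0^\lambda\Psi_q=y$. Write $\|\cdot\|$ for the norm of
$L^1[0,\lambda]$. The next lemma is a perturbed form of the conservation law used
in \cite{PW,W12} to solve this fixed point equation.

\begin{lemma}\label{l:stable}
For measurable $\Psi:[0,\lambda]\to[0,1]$, we have
$\|\Psi-\Psi_q\|\le C(1+\lambda)^2\|\Psi-\T\Psi\|$.
\end{lemma}

\begin{proof}
Let $A=\T\Psi$, $\eta=\Psi-A$, $\eps=\|\eta\|$, $L=1+\lambda$ and $b=1+A(0)$. We
may assume $\eps\le1/2$. Since $A'(x)=A(x)\Psi(\lambda-x)$ almost everywhere,
\[ \frac d{dx}\big(A(x)+A(\lambda-x)\big)=A(x)\eta(\lambda-x)-A(\lambda-x)\eta(x). \]
As $A(\lambda)=1$, this gives
\begin{equation}\label{conserve}
|A(x)+A(\lambda-x)-b|\le\eps,\qquad0\le x\le\lambda.
\end{equation}
Thus $A'=A(b-A+r)$ with $\|r\|\le L\eps$. Moreover $A(\theta)\ge1/4$, and
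$b-A\ge1/4$ on $[0,\theta]$. On that interval,
\[ \frac d{dx}\log\frac{b-A}A=-b-\frac{br}{b-A}. \]
Integrating from $\theta$, where the logarithm is $O(\eps)$, we get
\begin{equation}\label{logit}
\log\frac{b-A(x)}{A(x)}=b(\theta-x)+O(L\eps),\qquad0\le x\le\theta.
\end{equation}
The function $z\mapsto\log(1/z)-(1+z)\theta$ vanishes at $q$ and has derivative
at most $-(1+\theta)$ on $(0,1]$. By \eqref{logit} at $x=0$, its value at $A(0)$
is $O(L\eps)$. Hence $b=1+q+O(\eps)$. Now \eqref{logit} gives
$|A-\Psi_q|\le CL\eps$ on $[0,\theta]$, and \eqref{conserve} extends this to
$[0,\lambda]$.
\end{proof}

Let $G^\lambda$ consist of the edges with $n\ell_e<\lambda$, with weights
$\lambda-n\ell_e$. Let $\hat\Psi$ be the empirical distribution function of the
numbers $h_v=h_v(G^\lambda)\in[0,\lambda]$.

\begin{lemma}\label{l:emp}
We have $\E\|\hat\Psi-\Psi_q\|\lesssim1/(q\sqrt n)$.
\end{lemma}

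\begin{proof}
Since $\lambda\le2\log(n+1)$, we may assume $q\ge n^{-1/2}$. As
$e^\lambda\le q^{-2}$, Lemma \ref{l:pendant} gives
$a:=\E|\nabla_{u,v}(G^\lambda)|\lesssim1/(nq^2)$. Let $\E_v$ average over the
costs at $v$. By \eqref{cavity},
\[ \E_v1(h_v\le x)=\exp\Big(-\frac1n\sum_{u\ne v}
\big(\lambda-x-h_u(G^\lambda-v)\big)_+\Big). \]
The expected absolute difference between this and $(\T\hat\Psi)(x)$ is at most
$a+\lambda/n$.

Put $\xi_v=(1-\E_v)1(h_v\le x)$. The projections $\E_u,\E_v$ commute, and
$1-\E_u$ annihilates functions of $G^\lambda-u$. So for $u\ne v$,
\[ |\E\xi_u\xi_v|=|\E\,\xi_u(1-\E_u)\xi_v|
\le4\,\E\big|1(h_v\le x)-1(h_v(G^\lambda-u)\le x)\big|. \]
The integral of the right side over $x$ is $4a$. By Cauchy--Schwarz,
\[ \E\|\hat\Psi-\T\hat\Psi\|\le\sqrt{\lambda(4a+\lambda/n)}+\lambda(a+\lambda/n)
\lesssim\frac1{q\sqrt n}. \]
Now apply Lemma \ref{l:stable}.
\end{proof}

\subsection{Basic facts about matchings of a given size}

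Fix $1\le k\le n/2$, take $q=(n+1-2k)/(n+1)$, and define
\[ X_v=n\big(\mathcal C_k(K_n)-\mathcal C_{k-1}(K_n-v)\big),\quad
Y=\frac1n\sum_vX_v,\quad
\lambda^*=n\big(\mathcal C_k(K_n)-\mathcal C_{k-1}(K_n)\big). \]
Let $X$ be a random variable such that $\lambda-X$ has distribution function
$\Psi_q$. Thus $\E X=y$. Let $\mathcal W$ be the Wasserstein-$1$ distance between
the law of $X$ and the empirical law of the $X_v$.

\begin{lemma}\label{l:ensemble}
Almost surely, $0\le X_v\le\lambda^*$ for all $v$, and
$\mathcal W\le|Y-y|+2\|\hat\Psi-\Psi_q\|$.
\end{lemma}

\begin{proof}
The sequence $j\mapsto\mathcal C_j$ is almost surely strictly convex. Indeed,
switching an augmenting path turns optimal matchings of sizes $j-1$ and $j+1$ into
two distinct matchings of size $j$ with the same total cost.

Consider $M(G^t)=\max_j(tj-n\mathcal C_j)$ for $t>0$. For almost every $t$, the
optimal matchings of $G^t$ and $G^t-v$ differ by at most one path from $v$. So the
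first has the same size as the second or one more edge. Hence
$t\mapsto t-h_v(G^t)$ is nondecreasing.

At $t=\lambda^*$ the optimal size in $G^t$ jumps from $k-1$ to $k$. The optimal
size in $G^t-v$ is therefore at most $k-1$ just before $\lambda^*$ and at least
$k-1$ just after. By convexity, $k-1$ is optimal at $\lambda^*$. It follows that
$X_v=\lambda^*-h_v(G^{\lambda^*})$, which proves the first claim.

By monotonicity, the differences $X_v-(\lambda-h_v(G^\lambda))$ all have the same
sign. Their mean absolute value is thus
$|Y-\int_0^\lambda\hat\Psi|\le|Y-y|+\|\hat\Psi-\Psi_q\|$. The triangle inequality
gives the second claim.
\end{proof}

We bound $\lambda^*$ by a standard expansion argument; compare \cite{FS}.

\begin{lemma}\label{l:tail}
Uniformly in $k$, we have $\p(\lambda^*>C\log^2n)=O(n^{-10})$.
\end{lemma}

\begin{proof}
Call $e$ cheap if $n\ell_e\le d:=C_0\log n$. For large $C_0$, Chernoff and union
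bounds show that the graph of cheap edges has the following properties with
probability $1-O(n^{-10})$. All degrees are at least $d/2$. Every nonempty set
$U$ with $|U|\le n/1000$ spans fewer than $d|U|/100$ edges. Any two disjoint sets
of more than $n/25000$ vertices are joined by an edge. By the first two
properties, a set of $s\le n/25000$ vertices together with its neighbors has at
least $25s$ vertices.

Take the optimal $(k-1)$-matching. From two unmatched vertices, grow disjoint
alternating trees whose non-matching edges are cheap. Suppose that each has
$s\le n/25000$ vertices in its last level, and that at most $8s$ vertices have been
used. Each last level has at least $17s$ unused neighbors. If one is unmatched, we
have an augmenting path. Otherwise extend the first tree, and then the second, by
$2s$ new matching edges each. This doubles $s$ and preserves the bound on the used
vertices. Once $s>n/25000$, the last levels are joined by a cheap edge. In every
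case there is an augmenting path with $O(\log n)$ new edges, all cheap.
\end{proof}

\subsection{One step of the recursion}

Put
\[ \psi_{k,n}(s)=\E e^{is\mathcal C_k(K_n)},\qquad r=\E Y-y,\qquad
\gamma(q)=2(\lambda-y)-\Var X. \]
Integration against $\Psi_q$ gives $(1+q)\Var X=4I(y)-qy^2$, where
$I(y)=\int_0^yt(1+e^t)^{-1}dt$. Therefore
\begin{equation}\label{gamma}
\gamma(q)=\frac{2y(1-q)+qy^2-4I(y)}{1+q}.
\end{equation}
The numerator vanishes at $y=0$, and its derivative in $y$ is
$q(2e^y-2-y^2)+4yq^2/(1+q)\ge0$. So $\gamma$ is nonnegative and decreasing in $q$.
Also $\gamma\le2y$.

\begin{prop}\label{p:step}
We have $r\ge0$. If $\omega=s/n$ satisfies $|\omega|\le2n^{-1/2}\log n$, then
\[ \big|\psi_{k,n}(s)-e^{i\omega y-\omega^2\gamma(q)/2}\psi_{k-1,n-1}(s)\big|
\lesssim|\omega|\Big(r+\frac1{nq}\Big). \]
\end{prop}

\begin{proof}
Write $Z=e^{is\mathcal C_k(K_n)}$. Add a vertex $o$, and let
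\[ \Delta=n\big(\mathcal C_k(K_n)-\mathcal C_k(K_n+o)\big)=\max_v(X_v-n\ell_{ov})_+. \]
For $t\ge0$,
\begin{equation}\label{Delta}
\p(\Delta\le t\mid K_n)=\exp\Big(-\frac1n\sum_v(X_v-t)_+\Big).
\end{equation}
In particular, given $K_n$, the vertex $o$ is unmatched with probability $e^{-Y}$.
Given instead the value $\mathcal C_k(K_n+o)$, it is unmatched with probability
$q$, by symmetry. On this event the two optimal costs agree. We obtain the exact
identity
\begin{equation}\label{exact}
\E[e^{y-Y}Z]=\E[e^{-i\omega\Delta}Z].
\end{equation}
Let $R=e^{y-Y}-1+Y-y\ge0$. Taking $s=0$ in \eqref{exact} gives $\E R=r$, so
$r\ge0$. Since $|Y-y|\le C(\sqrt R+R)$, Lemmas \ref{l:emp} and \ref{l:ensemble}
give $\E\mathcal W\lesssim\sqrt r+r+1/(q\sqrt n)$.

We always have $\mathcal W\le\lambda+\lambda^*$ and $\lambda^*\le n\max_e\ell_e$.
So Lemma \ref{l:tail} and Cauchy--Schwarz give $\E(\lambda^*)^3\lesssim1$ and
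\begin{equation}\label{Wbound}
|\omega|\,\E[(\lambda+\lambda^*)\mathcal W]+\omega^2\lesssim\beta:=r+\frac1{nq}.
\end{equation}
Here we used $\sqrt{r/n}\le r+1/n$.

The equation $\T\Psi_q=\Psi_q$ says that $\exp(-\E(X-t)_+)=\Psi_q(t)$. Integrating
\eqref{Delta} therefore gives the first of the bounds
\[ |\E[\Delta\mid K_n]-(\lambda-y)|\le(\lambda+\lambda^*)\mathcal W,\qquad
\Big|\frac1n\sum_vX_v^2-\E X^2\Big|\le2(\lambda+\lambda^*)\mathcal W. \]
The second follows from the definition of $\mathcal W$. By \eqref{exact},
\eqref{Wbound} and $0\le\Delta\le\lambda^*$,
\[ \E[YZ]=y\,\E Z+\E[(1-e^{-i\omega\Delta})Z]+\E[RZ]
=\big(y+i\omega(\lambda-y)\big)\E Z+\tilde O(\beta). \]
Finally, by symmetry and Taylor's formula,
\begin{align*}
\psi_{k-1,n-1}(s)&=\E\Big[Z\cdot\frac1n\sum_ve^{-i\omega X_v}\Big]\\
&=\Big(1-i\omega y+\omega^2(\lambda-y)-\frac{\omega^2}2\E X^2\Big)\E Z
+\tilde O(|\omega|\beta)\\
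&=e^{-i\omega y+\omega^2\gamma(q)/2}\,\E Z+\tilde O(|\omega|\beta).
\end{align*}
Multiply by $e^{i\omega y-\omega^2\gamma(q)/2}$, which has modulus at most $1$.
\end{proof}

\subsection{Completing the proof}

\begin{proof}[Proof of Theorem \ref{t:pm}]
For $0\le j<n/2$, let $n_j=n-j$ and $k_j=n/2-j$. Let $q_j=(j+1)/(n-j+1)$, $y_j$
and $r_j$ be the corresponding parameters. With $q_{-1}=0$,
\[ q_j-q_{j-1}=\frac{n+2}{(n_j+1)(n_j+2)}=\frac{1+q_j}{n_j+2}. \]
The functions $y/(1+q)$ and $\gamma(q)$ are monotone and are $O(\log(1/q))$.
Comparing Riemann sums with integrals gives
\begin{align}
\sum_j\frac{y_j}{n_j}&=\int_0^1\frac{\log(1/q)}{1+q}\,dq+O\Big(\frac{\log n}n\Big)
=\frac{\pi^2}{12}+O\Big(\frac{\log n}n\Big),\label{mean}\\
n\sum_j\frac{\gamma(q_j)}{n_j^2}&=V+O\Big(\frac{\log n}n\Big),
\qquad V:=\int_0^1\gamma(q)\,dq.\label{variance}
\end{align}
The three terms of \eqref{gamma} integrate to $2\zeta(2)-2$, $2-\frac32\zeta(3)$
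and $-\frac12\zeta(3)$. For the last, integrate by parts twice and use
$\int_0^1q^{-1}\log^2(1+q)\,dq=\zeta(3)/4$. Hence $V=2(\zeta(2)-\zeta(3))$.

Telescoping gives $\E\,\mathcal C_{n/2}(K_n)=\sum_j(y_j+r_j)/n_j$. Since
$r_j\ge0$, \eqref{wast} and \eqref{mean} imply $\sum_jr_j=O(\log n)$. Also
$\sum_j1/(n_jq_j)=O(\log n)$. Iterate Proposition \ref{p:step} with $s=t\sqrt n$,
ending at $\psi_{0,n/2}=1$. The multipliers have modulus at most $1$, so the
errors add. By \eqref{mean} and \eqref{variance},
\begin{equation}\label{small}
\big|\E e^{it\sqrt n(\mathcal C_{n/2}(K_n)-\pi^2/12)}-e^{-Vt^2/2}\big|
\lesssim\frac{|t|}{\sqrt n},\qquad|t|\le\log n.
\end{equation}

For larger $t$ we adapt the classical row reduction for assignment problems.
Choose the first vertex with no incident edge of cost zero, and subtract its least
incident cost from all its edges. The optimum falls by that amount. By lack of
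memory, this amount is exponential with rate $n-1$ and independent of the new
costs, and the nonzero costs remain independent $\mathrm{Exp}(1)$ variables. Each
reduction creates one zero edge, so we can perform $n/2$ of them. Thus
$\mathcal C_{n/2}(K_n)$ is a sum of $n/2$ independent such exponentials and an
independent remainder. Consequently
\[ |\psi_{n/2,n}(t\sqrt n)|\le(1+t^2/n)^{-n/4}. \]
The integral of this bound against $dt/|t|$ over $|t|>\log n$ is $O(1/n)$.
Together with \eqref{small}, Fourier inversion proves the theorem.
\end{proof}

\section{Proofs of the general results}

\subsection{A covariance identity}

We use covariance interpolation, as in Chatterjee's perturbative method \cite{Ch}
and in the second order Poincar\'e inequalities of \cite{LPS}. Weights may here
take values in any measurable space. Let $\E_e$ average over the state of the pair
$e$, and put
\[ Q_e=1-\E_e,\qquad P_t=\prod_e(\E_e+tQ_e),\qquad\R=\int_0^1P_t\,dt. \]
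The operator $P_t$ resamples each pair with probability $1-t$. So $\R$ is a
positive operator that preserves means and contracts every $L^q$. Since
$D_yP_t=tP_tD_y$, we have $|D_y\R A|\le\R|D_yA|$.

Write $\int_e$ for the $\nu$-integral over the pair $e$. Direct calculation gives
\begin{equation}\label{one}
\E_e[A\,Q_eB]=\int_eD_xA\,D_xB-\int_eD_xA\int_eD_xB.
\end{equation}
Differentiating $\E[A\,P_tB]$ and integrating over $t\in[0,1]$ yields
\begin{equation}\label{cov}
\Cov(A,B)=\E\int D_xA\,\R D_xB\,d\nu-\sum_e\E\Big[\int_eD_xA\int_e\R D_xB\Big].
\end{equation}
If $B=f$ and $|D_xA|\le aH_x$, the last sum has absolute value at most $a\iota$,
where $\iota:=p\int H^2d\nu$. In particular,
\[ \Gamma:=\int D_xf\,\R D_xf\,d\nu\quad\text{satisfies}\quad
|\E\Gamma-\sigma_n^2|\le\iota. \]
By \eqref{one}, the Efron--Stein inequality gives $\Var A\le\E\int(D_xA)^2d\nu$.

\subsection{Proofs of Proposition \ref{p:cf} and Theorem \ref{t:add}}

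\begin{proof}[Proof of Proposition \ref{p:cf}]
Assume $\E f=0$, and let $\psi(s)=\E e^{isf}$. We have
\[ D_xe^{isf}=is\,e^{isf(G-e)}D_xf+O(s^2H_x^2), \]
and $G-e=G$ except with probability $p$. So \eqref{cov} gives
\[ \psi'(s)=-s\,\E[\Gamma e^{isf}]+O\Big(s^2\int H^3d\nu+|s|\iota\Big). \]
Apply \eqref{cov} again, with $A=\Gamma$ and $B=e^{isf}$. Since
$|\R D_yB|\le|s|H_y$ and $\int_eH\le1\le H_y$,
\[ |\Cov(\Gamma,e^{isf})|\le2|s|\,\E\int H_y|D_y\Gamma|\,\nu(dy)\le4|s|n\chi. \]
The last step uses $|D_y\Gamma|\le\int H_x(|D_yD_xf|+\R|D_yD_xf|)\,\nu(dx)$.
Therefore
\[ |\psi'(s)+\sigma_n^2s\psi(s)|\le Cs^2\Big(n\chi+\int H^3d\nu\Big)+C|s|\iota. \]
Integrate from $0$, with the integrating factor $e^{\sigma_n^2s^2/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:add}]
We use the isolated edges to smooth the distribution. Since $|\varphi|\le H$,
\eqref{reg} lets us fix $K$ such that $\p(H(w)\le K)\ge1/2$ and
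$\vartheta:=\Var(\varphi(w)\mid H(w)\le K)$ is bounded away from zero. Let $\mu$
be the corresponding conditional mean. Let $N$ count the isolated edges with
$H(w)\le K$, let $L$ be the sum of $\varphi(w)-\mu$ over them, and put
$f_0=f-L-\E f$. We have $\E N\asymp n$, and $\Var N\le Cn$ by Efron--Stein.

Condition on the unweighted graph, on the set of these $N$ edges, and on all other
weights. By additivity $f_0$ is then fixed, while $L$ is a sum of $N$ bounded
centered i.i.d.\ variables. Thus $\sigma_n^2=\Var f_0+\vartheta\E N\ge cn$, and
Efron--Stein gives $\sigma_n^2\le Cn$.

Let $Z$ be an independent standard normal variable. On $\{N\ge\E N/2\}$, the
classical Berry--Esseen theorem shows that the conditional law of $L$ is within
Kolmogorov distance $Cn^{-1/2}+C|N-\E N|/n$ of that of $(\vartheta\E N)^{1/2}Z$.
Hence the law of $f-\E f$ is within $Cn^{-1/2}$ of that of
$f_0+(\vartheta\E N)^{1/2}Z$.

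We have $|D_xL|\le4K$. Also $D_yD_xL=0$ unless $y$ meets an end of $x$ or a
neighbor of one. So $f_0$ has envelope $(1+4K)H$ and susceptibility at most
$C(1+\chi)$. By Proposition \ref{p:cf} and Fourier inversion, the Kolmogorov
distance from $f_0+(\vartheta\E N)^{1/2}Z$ to $\sigma_nZ$ is at most
\[ C\int_{\mathbb R}\big((1+\chi)n|s|^3+s^2\big)e^{-cns^2}\frac{ds}{|s|}
\le\frac{C(1+\chi)}{\sqrt n}.\qedhere \]
\end{proof}

\subsection{Proof of Theorem \ref{t:main}}

The next lemma replaces the increments $D_xf$ by arbitrary approximations. Its
proof uses the monotonicity argument of Shao and Zhang \cite{SZ}, which was
adapted to Poisson and Rademacher functionals in \cite{LPY,ERTZ}.

\begin{lemma}\label{l:stein}
Assume \eqref{reg}. For each $x=(e,w)$, let $g_x$ be a function of $G-e$ with
$|g_x|\le H_x$. Put
\[ \eps=\frac1n\E\int H_x|D_xf-g_x|\,d\nu,\quad
S_y=\int H_x^3|D_yg_x|\,\nu(dx),\quad
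\Sigma^2=\frac1n\E\int S_y^2\,\nu(dy). \]
Then $\K(f)\le C(n/\sigma_n^2)\big(\eps+(1+\Sigma)n^{-1/2}\big)$.
\end{lemma}

\begin{proof}
Here $\iota=O(1)$. Let $W=(f-\E f)/\sigma_n$, and let $\phi$ be the bounded
solution of $\phi'(t)-t\phi(t)=1(t\le z)-\Phi(z)$. We have $|\phi'|\le1$, and
$t\phi(t)$ is increasing and bounded by $1$ in absolute value
\cite[Lemma 2.3]{CGS}. So $\phi'$ is the difference of two increasing functions.
Their sum $h$ satisfies $|h|\le2$ and
\[ |\phi(t+a)-\phi(t)-a\phi'(t)|\le a\big(h(t+a)-h(t)\big). \]
Use this in \eqref{cov}, with $t=W(G-e)$ and $a=D_xW$. Since $G-e=G$ except with
probability $p$,
\begin{equation}\label{stein}
\sigma_n^2\,\big|\E[\phi'(W)-W\phi(W)]\big|
\le\E|\Gamma-\E\Gamma|+\E\int D_xh(W)\,D_xf\,|\R D_xf|\,d\nu+C.
\end{equation}
Replacing $D_xf$ by $g_x$ in both terms, including inside $\Gamma$, costs at most
$Cn\eps$.

The variable $\Gamma_g=\int g_x\R g_x\,d\nu$ satisfies
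$|D_y\Gamma_g|\le S_y+\R S_y$. So $\Var\Gamma_g\le4n\Sigma^2$, which controls the
first term.

For the second, put $u_x=g_x|\R g_x|$ and $\xi_e=Q_e[1(e\in G)u_{(e,w_e)}]$. By
\eqref{one},
\[ \E\int D_xh(W)\,u_x\,d\nu=\E\Big[h(W)\sum_e\xi_e\Big]+O(1). \]
For $e\ne e'$, we have $\E\xi_e\xi_{e'}=\E[Q_{e'}\xi_e\,Q_e\xi_{e'}]$. Hence
\[ \E\Big(\sum_e\xi_e\Big)^2\le\sum_e\E\xi_e^2+\sum_{e\ne e'}\E(Q_{e'}\xi_e)^2
\le\E\int u_x^2\,d\nu+\E\iint(D_yu_x)^2\,d\nu\,d\nu. \]
Now $|u_x|\le H_x^2$ and $(D_yu_x)^2\le2H_x^3(|D_yg_x|+\R|D_yg_x|)$. So the right
side is at most $Cn(1+\Sigma)$. Substitute these bounds into \eqref{stein}.
\end{proof}

We choose $g_x$ from nested intervals. Then an edge at distance $j$ from $x$ can
move $g_x$ by no more than the approximation error at depth $j$.

\begin{proof}[Proof of Theorem \ref{t:main}]
Write $\tau=\tau_n$ and $\Theta=\sum_{j<k}\Lambda^j\delta_j^{1/2}\ge1$. Bounded $n$
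can be absorbed into $C$, since $\sigma_n^2\le Cn$. We may also assume
$\Lambda^k\tau\le1$. Indeed, if $k_0$ is the largest such $k$, then
$1\le\Lambda^{k_0+1}\tau$, so the bound for $k_0$ implies those for $k>k_0$.

Using extra independent randomness, mark each weight as typical or atypical, so that
the typical weights have sub-probability law $F_n\wedge F$. A weight is atypical
with probability at most $\tau^2$. We treat the mark as part of the weight.

For $x=(e,w)$ with $e=(v,u)$, let $\B_j=B_j(v,G-e+x)$, and let $d_x$ be the
distance from $v$ in $G-e+x$. Let $\G_j$ be the event that $\B_j$ is a tree with at
most $1/\tau$ vertices and only typical weights. These events decrease in $j$.
Starting from $I_0=[-H_x,H_x]$, put
\[ I_j=\begin{cases}I_{j-1}\cap[L_j,U_j]&\text{on }\G_j,\\
I_{j-1}&\text{otherwise},\end{cases}\qquad r_j=|I_j|\,1_{\G_j}. \]
Here $L_j,U_j$ are evaluated at $(\B_j,B_j(v,G-e))$. On $\G_j$ this pair is
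determined by $\B_j$. By (A1), every $I_j$ contains $D_xf$. Let $g_x$ be the left
endpoint of $I_k$.

For fixed $e$, expectations below also average over $w$. Let $V_j(a)$ be the set of
vertices within distance $j$ of $a$ in $G$, and put
$Z_j=\sum_{a\in V_j(u)\cup V_j(v)}|V_j(a)|$. In Section \ref{s:tech} we prove that
\begin{equation}\label{tech}
\begin{gathered}
\|r_j\|_2\le C\delta_j^{1/2},\qquad\p(|\B_k|>1/\tau)\le C\tau,\\
\big\|r_j|\B_j|\big\|_2+\big\|r_jZ_j^{1/2}\big\|_2\le Cb_j,
\qquad b_j:=\Lambda^j\delta_j^{1/2}+\Lambda^{-j},
\end{gathered}
\end{equation}
where $|\B_j|$ counts vertices. Note that $\sum_{j<k}b_j\le C\Theta$.

\emph{The bound on $\eps$.} We have $|D_xf-g_x|\le|I_k|\le2H_x$. Also $|I_k|=r_j$
for the last $j\le k$ at which $\G_j$ holds. The event that $w$ is atypical
contributes at most $C\tau$ to $\E[H_x|I_k|]$, by Cauchy--Schwarz. So does the event
$|\B_k|>1/\tau$, which is independent of $w$. Given $w$ and $\B_j$, on $\G_j$, the
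next generation creates a cycle or an atypical weight other than $w$ with
probability at most
\[ |\B_j|^2(p+np^2)+\lambda_n\tau^2|\B_j|\le C\tau|\B_j|. \]
By Cauchy--Schwarz and \eqref{tech},
\[ \eps\le C\Big(\delta_k^{1/2}+\tau+\tau\sum_{j<k}b_j\Big)
\le C(\delta_k^{1/2}+\tau\Theta). \]

\emph{The bound on $\Sigma$.} Let $y$ lie on a pair $e'\ne e$, and let $j$ be the
smaller value of $d_x$ at the ends of $e'$. Neither $j$ nor $\B_j$ depends on the
state of $e'$. If $j\ge k$ or $\G_j$ fails, then $D_yg_x=0$. Otherwise both values
of $g_x$ lie in the same interval $I_j$. Thus
\[ S_y\le\sum_{j<k}\sum_{a\in e'}S_{a,j},\qquad
S_{a,j}:=\int H_x^3\,r_j\,1(d_x(a)=j)\,\nu(dx). \]
If $d_x(a)=j$, then $e$ meets $V_j(a)$. By Cauchy--Schwarz and \eqref{reg},
\[ S_{a,j}^2\le C|V_j(a)|\int r_j^2\,1\big(a\in V_j(u)\cup V_j(v)\big)\,\nu(dx). \]
Summing over $a$ and using \eqref{tech} gives $\sum_a\E S_{a,j}^2\le Cnb_j^2$. By
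Minkowski's inequality, $\Sigma\le C\sum_{j<k}b_j\le C\Theta$. Since
$n^{-1/2}\le\tau$, Lemma \ref{l:stein} completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{t:sharp}}

\emph{Upper bounds.} If $\lambda^2\alpha<1$, choose $\Lambda$ with
$\Lambda^2\alpha<1$ in Theorem \ref{t:main}, and let $k\to\infty$. Otherwise
$\lambda>1$. Taking $k=\lfloor\frac12\log_\Lambda n\rfloor$ gives
$\K(f)\le Cn^{-\log(1/\alpha)/(4\log\Lambda)}$ for every $\Lambda>\lambda$.

\emph{The examples.} Take $p=\lambda/n$ and weights uniform on $[0,1]$. The first two
binary digits of $w_e$ give independent uniform signs $\xi_e^1,\xi_e^2$. Put
$S_i=\sum_{e\in G}\xi_e^i$. The function $S_1$ has Property GLA with $\delta_k=0$.
It is integer valued with variance of order $n$, so $\K(S_1)\ge cn^{-1/2}$. This
settles the first case.

In the second case, we add a nonlinear term which tree neighborhoods cannot detect.
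Let $\ell$ be the largest odd integer with $\lambda^\ell\le n/\log^3n$, and let
$a=\alpha^{\ell/4}$. Then $a\ge n^{-\log(1/\alpha)/(4\log\lambda)}$. Let $\pi_i^+$
be the largest number of edge-disjoint $\ell$-cycles on each of which $\sum\xi^i_e$
is positive. Define $\pi_i^-$ in the same way with negative sums. Set
\[ A_i=\arctan\frac{\pi_i^+-\pi_i^-}{\sqrt n},\qquad f=S_1+S_2+a\sqrt n\,A_1A_2, \]
omitting the last term for small $n$.

Changing one pair changes each $\pi_i^\pm$ by at most $1$, and so changes the last
term by at most $7a$. Thus $f$ has a constant envelope. Suppose that $B_k(v,G)$ and
$B_k(v,G^e)$ are trees. If $\ell\le2k$, then $e$ lies on no $\ell$-cycle in either
graph, and the last term does not change. If $\ell>2k$, it changes by at most
$7\alpha^{k/2}$. The change in $S_1+S_2$ can be read from the edges at the root.
Hence Property GLA holds with $\delta_k=196\alpha^k$.

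Let $\E_G$ denote expectation given the unweighted graph. Under it, $(S_1,A_1)$ and
$(S_2,A_2)$ are i.i.d.\ and symmetric under negation. So $\E f=0$,
$\sigma_n^2\asymp n$, and all but one of the terms in $\E f^3$ vanish:
\begin{equation}\label{third}
\E f^3=6a\sqrt n\,\E\big[(\E_G[S_1A_1])^2\big]\ge6a\sqrt n\,(\E[S_1A_1])^2.
\end{equation}

Call an $\ell$-cycle \emph{solitary} if it shares no edge with another $\ell$-cycle.
If a cycle is not solitary, two of its vertices are joined by a path of length at
most $\ell$ using none of its edges. Given that the cycle is present, this has
probability at most $\ell^2\sum_{j\le\ell}\lambda^j/n=o(1)$. So the expected number
of solitary cycles is $(1+o(1))\lambda^\ell/(2\ell)\ge cn/\log^4n$.

Since $A_1$ increases in each sign, $\E_G[\xi_e^1A_1]\ge0$ for every edge. Consider a
solitary cycle with sign sum $T$. Then $\pi_1^+-\pi_1^-=\operatorname{sgn}T+U$,
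where $U$ is centered and independent of $T$ under $\E_G$. If $G$ has at most
$\lambda n$ edges, then $\E_GU^2\le Cn$ by Efron--Stein, and hence
\[ \E_G[TA_1]=\frac{\E_G|T|}2\,
\E_G\Big[\arctan\frac{U+1}{\sqrt n}-\arctan\frac{U-1}{\sqrt n}\Big]\ge\frac c{\sqrt n}. \]
The graph has more than $\lambda n$ edges with exponentially small probability.
Summing over solitary cycles gives $\E[S_1A_1]\ge c\sqrt n/\log^4n$.

By \eqref{third}, $W=f/\sigma_n$ satisfies $\E W^3\ge ca/\log^8n$. Every moment of
$W$ is bounded in $n$. Writing the third moment in terms of the distribution
function, we get
\[ |\E W^3|\le Ct^3\K(f)+C_mt^{-m},\qquad t\ge1,\ m\ge1. \]
Take $t=n^\eta$, with $\eta>0$ arbitrarily small and then $m$ large. This gives
$\K(f)\ge an^{-o(1)}$. \qed

\section{Estimates for neighborhoods}\label{s:tech}

We prove \eqref{tech}, keeping the notation of the proof of Theorem \ref{t:main}. A
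likelihood ratio replaces the coupling used in \cite{Cao}, and so no additive error
appears in the first bound.

\begin{lemma}
For $j\ge0$, we have $\E r_j^2\le C\delta_j$.
\end{lemma}

\begin{proof}
The case $j=0$ follows from \eqref{reg}. For $j\ge1$, fix a rooted tree of depth at
most $j$ with a distinguished edge at the root. Suppose it has $m\le1/\tau$
vertices, of which $m'$ have depth less than $j$, and $b$ automorphisms fixing both
ends of that edge. The tree $\tilde T_j$ has this shape with probability
$\lambda^{m-2}e^{-\lambda m'}/b$. For $\B_j$ the probability is at most
$\lambda_n^{m-2}(1-p)^{m'(n-m)}/b$. The ratio is at most
\[ (\lambda_n/\lambda)^{m-2}\exp\big(m|\lambda_n-\lambda|+\lambda_nm^2/n\big)\le C. \]
The law of typical weights is dominated by $F$. So on $\G_j$, the law of $\B_j$ up
to relabeling is dominated by $C$ times that of $\tilde T_j$. Since
$r_j\le U_j-L_j$ on $\G_j$, (A2) and the definition of $\delta_j$ finish the proof.
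\end{proof}

\begin{lemma}
If $\Lambda^k\tau\le1$, the remaining bounds in \eqref{tech} hold.
\end{lemma}

\begin{proof}
Fix $\max(\lambda,1)<\Lambda_0<\Lambda$. The size of $V_j(v)$ is stochastically
dominated by the population up to generation $j$ of a branching process with
Binomial$(n,p)$ offspring. By the Marcinkiewicz--Zygmund inequality, its generation
sizes satisfy $\|Y_{j+1}\|_m\le\lambda_n\|Y_j\|_m+C_m\|Y_j\|_m^{1/2}$ for $m\ge2$.
Hence $\||V_j(v)|\|_m\le C_m\Lambda_0^j$ for every $m$. By H\"older's inequality and
the symmetry of the relation $a\in V_j(v)$,
\[ \E\Big(\sum_{a\in V_j(v)}|V_j(a)|\Big)^m
\le\E\sum_{a\in V_j(v)}\big(|V_j(v)|^{2m-1}+|V_j(a)|^{2m-1}\big)
=2\,\E|V_j(v)|^{2m}. \]
So both $Y=|\B_j|$ and $Y=Z_j^{1/2}$ satisfy $\|Y\|_m\le C_m\Lambda_0^j$ for every
$m$. Both are independent of $w$. Taking $m$ large,
\[ \|r_jY\|_2\le\Lambda^j\|r_j\|_2+2\|H\|_2\,\|Y1(Y>\Lambda^j)\|_2\le Cb_j. \]
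Finally, $\Lambda_0^k\tau\le\tau^c$ with $c=1-\log\Lambda_0/\log\Lambda>0$. Markov's
inequality with a large $m$ gives $\p(|\B_k|>1/\tau)\le C\tau$.
\end{proof}

\section{Concluding remarks}

Theorem \ref{t:sharp} identifies the exponent guaranteed by Property GLA. When
$\lambda^2\alpha\ge1$, it leaves the factor $n^{o(1)}$ undetermined.

We expect that the logarithms in Theorems \ref{t:ec} and \ref{t:pm} can be removed,
but we have not proved this. For edge cover they come from truncating costs and
frequencies. For perfect matching there is a further loss, because we bound
$\E[RZ]$ by $\E R$ at each step, and we control the sum of these terms only by
$O(\log n)$. The proof of Theorem \ref{t:pm} also uses the exponential law in
\eqref{wast} and \eqref{exact}, so other cost distributions would need a further
argument.

\begin{thebibliography}{99}
\bibitem{Ald} Aldous, D. (2001). The $\zeta(2)$ limit in the random assignment
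problem. \emph{Random Structures Algorithms} \textbf{18}, 381--418.
\bibitem{Cao} Cao, S. (2021). Central limit theorems for combinatorial optimization
problems on sparse Erd\H{o}s--R\'enyi graphs. \emph{Ann. Appl. Probab.} \textbf{31}.
arXiv:1905.08366.
\bibitem{Ch} Chatterjee, S. (2008). A new method of normal approximation.
\emph{Ann. Probab.} \textbf{36}, 1584--1610.
\bibitem{CGS} Chen, L. H. Y., Goldstein, L., Shao, Q.-M. (2011). \emph{Normal
Approximation by Stein's Method}. Springer.
\bibitem{ERTZ} Eichelsbacher, P., Redno\ss, B., Th\"ale, C., Zheng, G. (2021). A
simplified second-order Gaussian Poincar\'e inequality in discrete setting with
applications. arXiv:2108.05216.
\bibitem{FS} Frieze, A., Sorkin, G. (2007). The probabilistic relationship between the
assignment and asymmetric traveling salesman problems. \emph{SIAM J. Comput.}
\textbf{36}.
\bibitem{GNS} Gamarnik, D., Nowicki, T., Swirszcz, G. (2006). Maximum weight
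independent sets and matchings in sparse random graphs. \emph{Random Structures
Algorithms} \textbf{28}, 76--106.
\bibitem{HW} Hessler, M., W\"astlund, J. (2008). Concentration of the cost of a random
matching problem. Preprint.
\bibitem{JLS} Jing, S., Lam, W.-K., Sen, A. (2026). Central limit theorem of maximum
weight matching on random graphs with prescribed degrees. arXiv:2609.39219.
\bibitem{LPY} Lachi\`eze-Rey, R., Peccati, G., Yang, X. (2022). Quantitative two-scale
stabilization on the Poisson space. \emph{Ann. Appl. Probab.} \textbf{32}.
\bibitem{LPS} Last, G., Peccati, G., Schulte, M. (2016). Normal approximation on
Poisson spaces: Mehler's formula, second order Poincar\'e inequalities and
stabilization. \emph{Probab. Theory Related Fields} \textbf{165}.
\bibitem{MPS} Malatesta, E. M., Parisi, G., Sicuro, G. (2019). Fluctuations in the
random-link matching problem. \emph{Phys. Rev. E} \textbf{100}, 032102.
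\bibitem{Mor} Mordant, G. (2026). A central limit theorem for the random assignment
problem. arXiv:2608.05123.
\bibitem{PW} Parisi, G., W\"astlund, J. (2017). Mean field matching and TSP in
pseudo-dimension 1. arXiv:1801.00034.
\bibitem{SZ} Shao, Q.-M., Zhang, Z.-S. (2019). Berry--Esseen bounds of normal and
nonnormal approximation for unbounded exchangeable pairs. \emph{Ann. Probab.}
\textbf{47}.
\bibitem{SW} Sturm, A., Wemheuer, M. (2024). A central limit theorem for functions on
weighted sparse inhomogeneous random graphs. arXiv:2404.12740.
\bibitem{W08} W\"astlund, J. (2008). Random matching problems on the complete graph.
\emph{Electron. Commun. Probab.} \textbf{13}, 258--265.
\bibitem{W12} W\"astlund, J. (2012). Replica symmetry of the minimum matching.
\emph{Ann. of Math.} \textbf{175}, 1061--1091.
\end{thebibliography}
\end{document}
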